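\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cO}{{\mathcal O}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
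\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title{Motivic sheaves and higher Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the first obstruction to the equivalence of Voevodsky's motives
with the derived category of Nori motives. It follows that, given the standard
conjectures and the injectivity of the Abel--Jacobi map over $\Qb$, the
equivalence holds over every base of characteristic zero if and only if Ayoub's
motivic Hopf algebra is concentrated in degree zero.
\end{abstract}

\maketitle

Nori attached an abelian category $\cM(k)$ of mixed motives to each subfield
$k\subset\C$ \cite{hm}. Arapura \cite{arapura, arapuraR} extended it to a
category of motivic sheaves, in which the Leray spectral sequence can be formed.
A variant $\cM(S)$, coming from the work of Ivorra and Morel, is now known to
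carry the six operations \cite{im, terenzi, tubach}. The main open part of
Beilinson's conjecture on motivic sheaves \cite{beilinson} is the link with
algebraic cycles: the realization functor
$$F:\DM_c(S)\to D^b\cM(S)$$
from Voevodsky's category should be an equivalence. (Coefficients are rational
throughout.) Over a point, this says that the maps
$$r_m:\CH^p(X,m)\to \Hom_{D^b\cM(k)}\bigl(\one, R\Gamma(X)(p)[2p-m]\bigr)$$
are bijective for all smooth projective $X$.

Our main result describes the first place where this can fail. The map $r_0$ is
surjective exactly when the standard conjectures hold. If they hold and $r_j$ is
bijective for $j<m$, then $r_m$ is automatically surjective. Its kernel, modulo
the action of homologically trivial correspondences, is computed by
$$\bigoplus_{n\ge 1}\Gr^W_{m+1-n}\,\cU_n,$$
where $\cU_n$ is a direct summand of the $n$th homology group of Ayoub's motivic
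Hopf algebra $\cH$ (theorems \ref{thm:chow} and \ref{thm:higher}). Ayoub
conjectures that these homology groups vanish.

Now grant two classical conjectures about cycles over $\Qb$, namely the standard
conjectures and the injectivity of the Abel--Jacobi map. We deduce that over
every field $K\subset\C$, Nori's category satisfies Beilinson's formula
$$\Gr^\nu \CH^p(X)\cong \Ext^\nu_{\cM(K)}\bigl(\one,H^{2p-\nu}(X)(p)\bigr),$$
and that every extension of $\one$ by $\Q(1)$, or by $H_1$ of an abelian variety,
comes from a $1$-motive, as Deligne predicted \cite[2.4]{deligne}. Furthermore,
$F$ is an equivalence for all $S$ if and only if Ayoub's conjecture holds over
$\Qb$ (theorem \ref{thm:main}). So these three conjectures imply
Beilinson--Soul\'e vanishing for all fields of characteristic zero. This falls
short of an unconditional comparison: none of the three is proved here.

The closest earlier results are the following. Hanamura \cite{hanamura} obtained
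the motivic $t$-structure from the standard conjectures, Murre's conjectures and a
generalized Beilinson--Soul\'e vanishing. Tubach \cite{tubach} showed that $F$ is
an equivalence if this $t$-structure exists over all fields of characteristic
zero. Ayoub \cite[\S 2.4]{ayoub} proposed to combine his vanishing conjecture with
a second one, which compares Voevodsky's category with comodules over $\cH$. Here
the Beilinson--Soul\'e vanishing is a conclusion, and Ayoub's second conjecture is
replaced by statements about ordinary Chow groups over one field. The principle
that injectivity of a cycle map leads to surjectivity of the next one is due to
Jannsen \cite[\S 9]{jannsen}; see also M. Saito \cite{saitoH}. The idea of using
Abel--Jacobi maps over $\Qb$ to control Chow groups over larger fields appears in
\cite{gg, saitoA}. Deligne's prediction was proved for effective Nori motives by
Ayoub and Barbieri-Viale \cite{abv}. Our method combines Bondarko's weight
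structures \cite{bondarko} with the view of $\cH$ as a bar construction, for which
see \cite{iwanari, pridham}.

\section{The comparison functor}

Fix a subfield $k\subset\C$. We begin with the facts that will be quoted.

The category $\cM=\cM(k)$ is neutral Tannakian, with the Betti realization
$\omega$ as fibre functor. Its objects have weight filtrations, the functors
$\Gr^W_w$ are exact, and pure objects are semisimple. The category
$\cS\subset\cM$ of direct sums of pure objects is Andr\'e's category
\cite{andre}; see \cite[thm 6.4.1]{arapura} and \cite[\S 10.2]{hm}. Thus a simple
object of weight $w$ is a summand of some $H^{w+2p}(X)(p)$ with $X$ smooth and
projective, and $\Hom(\one,H^{2p}(X)(p))$ is the space of motivated classes. By the
\emph{standard conjectures over $k$} we mean the Lefschetz standard conjecture for
all smooth projective $k$-varieties. Equivalently, all motivated classes are
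algebraic.

Let $\DM=\DM(k)$ be the stable $\infty$-category of Voevodsky motives, and let
$h(X)$ be the dual of the motive of $X$. Let $\cC\subset\DM$ be the category of
Chow motives, that is, of summands of finite sums of objects $h(X)(p)[2p]$ with $X$
smooth and projective. These are dualizable compact generators of $\DM$, and
$\cC$ is stable under duals and tensor products. One has
$$\Hom(\one,h(X)(p)[2p-m])=\CH^p(X,m),$$
and $\Hom(P,P'[i])=0$ for $P,P'\in\cC$ and $i>0$ \cite{voevodsky, bondarko}.

Put $\cD=\Ind D^b\cM$. By passage to filtered colimits, we regard objects of
$\Ind\cM$ as objects of $\cD$, and we extend the functors $H^i$ and $\omega$ to
$$H^i:\cD\to\Ind\cM,\qquad \omega:\cD\to D(\Q).$$
There is a symmetric monoidal, colimit preserving functor $F:\DM\to\cD$ such that
$Fh(X)=R\Gamma(X)$ and $B=\omega F$ is the Betti realization \cite{cg, tubach}. Since
$F$ takes dualizable compact generators to compact objects, its right adjoint $F_*$
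preserves colimits and satisfies the projection formula
$F_*(FP\otimes Y)=P\otimes F_*Y$. We set
$$N=F_*\one,\qquad J=\fib(\one\to N).$$

For a quasiprojective variety $S$ over a field of characteristic zero, $\cM(S)$ will
denote the constructible heart of the derived category of perverse Nori motives
\cite{im}. That derived category is $D^b\cM(S)$ by \cite{tubach}, and over a subfield
of $\C$ one recovers Nori's category. The objects $N_S$ and $J_S$ of $\DM(S)$ are
defined as above.

\begin{thm}[Tubach \cite{tubach}]\label{thm:tubach}
The algebra $N_S$ is the pullback of $N_{\Spec\Q}$, and $F$ identifies
$\Ind D^b\cM(S)$ with the category of $N_S$-modules in $\DM(S)$.
\end{thm}

Let $\cP\subset D^b\cM$ consist of the complexes $Y$ such that $H^i(Y)$ is pure of
weight $i$ for all $i$. Let $I'$ be the ideal of morphisms in $\cP$ which vanish on
cohomology, and let $I$ be the ideal of homologically trivial morphisms in $\cC$.

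\begin{lemma}\label{lemma:pure}
\-
\begin{enumerate}
\item Each $Y\in\cP$ is isomorphic to $\bigoplus H^i(Y)[-i]$, and
$\Hom(Y,Y'[i])=0$ for $Y,Y'\in\cP$ and $i>0$. The objects of $\cP$ generate $\cD$.
\item $F(\cC)\subset\cP$, and each object of $\cP$ is a summand of some $FP$ with
$P\in\cC$.
\item The functor $\bigoplus H^i$ gives an equivalence $\cP/I'\cong\cS$. The functor
$\cC/I\to\cP/I'$ is faithful, and it is full if and only if the standard conjectures
hold over $k$.
\item If $Y\in\cP$ has no cohomology in degrees $>d$, then every element of
$(I')^r(Y,Y')$ factors through $\tau^{\le d-r}Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $V'\in\Ind\cM$ has weights $\ge w$, and let $E'$ be its injective hull.
Then $W_{w-1}E'=0$. So $W_wE'$ is semisimple, and therefore lies in $V'$. Thus $E'/V'$
has weights $\ge w+1$. By induction, the $n$th term of the minimal injective
resolution of $V'$ has weights $\ge w+n$. Hence $\Ext^n(V,V')=0$ when $V,V'$ are pure
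of weights $a,w$ and $n>a-w$. This gives the splitting and the vanishing in (1).
Generation follows from the weight filtration.

Parts (2) and (3) follow from (1) and the description of $\cS$. For (4), note that a
morphism in $\cP$ has components in $\Ext^{i-j}(H^iY,H^jY')$ with $j\le i$. It lies in
$I'$ exactly when the components with $j=i$ vanish.
\end{proof}

\section{Connective objects}

By a $\cC$-module we mean a contravariant $\Q$-linear functor from $\cC$ to vector
spaces. An object $Z\in\DM$ has homotopy modules
$$\pi_jZ:P\mapsto\Hom(P[j],Z),$$
and $Z=0$ if all of these vanish. Call $Z$ \emph{$m$-connective} if $\pi_jZ=0$ for
$j<m$, and \emph{connective} if it is $0$-connective. Given a module $L$, let
$IL\subset L$ be the submodule spanned by the images of the maps $L(z)$ with $z\in I$.
Given also a covariant linear functor $T$ from $\cC$ to vector spaces, let
$L\otimes_\cC T$ be the quotient of $\bigoplus_P L(P)\otimes T(P)$ by the relations
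$L(u)l\otimes t=l\otimes T(u)t$. This is right exact in $L$. We use the same
terminology for $(\cD,\cP,I')$.

The next lemma is standard (compare \cite[\S 4]{bondarko}). It holds for $(\cD,\cP)$
with the same proof.

\begin{lemma}\label{lemma:conn}
\-
\begin{enumerate}
\item The connective objects form the smallest class which contains $\cC$ and is closed
under colimits and extensions.
\item Let $\Theta:\DM\to D(\Q)$ preserve colimits, and suppose that $H_j\Theta(P)=0$
for $P\in\cC$ and $j<0$. If $Z$ is connective, then $H_j\Theta(Z)=0$ for $j<0$, and
$u\otimes t\mapsto\Theta(u)t$ is an isomorphism
$$\pi_0Z\otimes_\cC H_0\Theta\cong H_0\Theta(Z).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The smallest class in question consists of connective objects, and it is the
nonnegative part of a homologically indexed $t$-structure
\cite[prop 1.4.4.11]{lurie}. Let $Z$ be connective, and let $Z'$ be its truncation in
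negative degrees. Then $\pi_jZ'$ vanishes for $j\ge0$ by orthogonality, and for $j<0$
by the long exact sequence. So $Z'=0$. This proves (1) and the first claim of (2).

Choose a sum $P_0$ of objects of $\cC$, and a map $P_0\to Z$ which is surjective on
$\pi_0$. Its fibre is connective, so it receives a map of the same kind from a sum
$P_1$. Both $\pi_0(-)\otimes_\cC H_0\Theta$ and $H_0\Theta$ turn
$P_1\to P_0\to Z\to0$ into an exact sequence, and they agree on $P_0$ and $P_1$.
\end{proof}

The objects $\one$ and $N$ are connective, and the maps $r_m$ of the introduction form
the morphism of modules $r_m:\pi_m\one\to\pi_mN$. Let $K_m$ be its kernel. There are
exact sequences
\begin{equation}\label{eq:J}
0\to\coker r_{m+1}\to\pi_mJ\to K_m\to0 .
\end{equation}
So for $m\ge 0$, the object $J$ is $m$-connective exactly when $r_j$ is bijective for
$j<m$ and $r_m$ is surjective.

We will test modules with a regraded Betti realization. Define colimit preserving
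functors $\beta:\cD\to D(\Q)$ and $b:\DM\to D(\Q)$ by
$$\beta(Y)=\bigoplus_w\omega(\Gr^W_wY)[w],\qquad b=\beta F .$$
Thus
\begin{equation}\label{eq:beta}
H_j\beta(Y)=\bigoplus_w\omega\bigl(\Gr^W_wH^{w-j}(Y)\bigr).
\end{equation}
The restrictions of $\beta$ to $\cP$ and of $b$ to $\cC$ are concentrated in degree
zero. We view them as functors to vector spaces.

\begin{lemma}\label{lemma:nak}
A $\cP$-module $L$ satisfies $L\otimes_\cP\beta=0$ if and only if $L=I'L$. If the
standard conjectures hold over $k$, then a $\cC$-module $L$ satisfies
$L\otimes_\cC b=0$ if and only if $L=IL$.
\end{lemma}

\begin{proof}
We have $L\otimes_\cP\beta=(L/I'L)\otimes_\cS\omega$. Since $\cS$ is semisimple, $L/I'L$
is a direct sum of representable modules $\Hom(-,V_a)$, and the tensor product is
$\bigoplus\omega(V_a)$. This proves the first statement. Under the standard
conjectures, $\cS$ is the idempotent completion of $\cC/I$ by lemma~\ref{lemma:pure}.
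So the two categories have the same modules, and the same argument applies.
\end{proof}

\section{Ayoub's Hopf algebra}

Let $B_*$ and $\omega_*$ be the right adjoints of $B$ and $\omega$. Ayoub's motivic Hopf
algebra is the complex $\cH=BB_*\Q$. He describes $\cH\otimes\C$ explicitly, by means of
algebraic differential forms on polydiscs \cite{ayoub}. By \emph{Ayoub's conjecture
over $k$} we mean the statement
$$H_n(\cH)=0\quad\text{for } n>0 .$$

Let $\cO\in\Ind\cM$ be the regular representation of the Tannakian group of $\cM$, and let
$E$ be the injective hull of $\one$. Both are injective, and $E$ is a summand of $\cO$.

\begin{lemma}\label{lemma:inj}
If $E'\in\Ind\cM$ is injective and $Y\in D^b\cM$, then
$\Hom_\cD(Y,E')=\Hom(H^0Y,E')$. Consequently $\omega_*\Q=\cO$, and
$$\pi_0E=\Hom(-,\one)/I'(-,\one),\qquad \pi_jE=0\text{ for }j\ne0 .$$
\end{lemma}

\begin{proof}
Write $E'$ as the union of its subobjects $E'_\alpha\in\cM$. It is enough to see that
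$\varinjlim\Ext^i(V,E'_\alpha)=0$ for $V\in\cM$ and $i>0$. A class in
$\Ext^i(V,E'_\alpha)$ is killed by some monomorphism $E'_\alpha\to V'$ in $\cM$, and the
inclusion $E'_\alpha\subset E'$ extends to $V'$. This proves the first statement. The
others follow because $\Hom(V,\cO)=\omega(V)^\vee$, and because the socle of $E$ is
$\one$.
\end{proof}

Therefore $\cH=\omega FF_*\cO$, and the counit $FF_*\cO\to\cO$ gives a map
$\cH\to\omega(\cO)$.

\begin{thm}[Ayoub \cite{ayoub}, Choudhury--Gallauer \cite{cg}]\label{thm:cg}
One has $H_n(\cH)=0$ for $n<0$, and $H_0(\cH)\to\omega(\cO)$ is an isomorphism.
\end{thm}

Define
$$\Psi(Y)=\fib(FF_*Y\to Y),\qquad \kappa=F_*E,\qquad \cU_n=H^{-n}\Psi(E).$$
The functor $\Psi:\cD\to\cD$ preserves colimits, and
$\Psi(FP\otimes Y)=FP\otimes\Psi(Y)$ by the projection formula. For $P\in\cC$, the counit
$FF_*FP\to FP$ is a retraction of $F(P\to P\otimes N)$. This gives an isomorphism
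\begin{equation}\label{eq:Psi}
\Psi(FP)\cong F(P\otimes J)[1]
\end{equation}
which is natural in $P$. By lemma~\ref{lemma:inj}, $\pi_j\kappa=0$ for $j\ne0$.

\begin{lemma}\label{lemma:U}
\-
\begin{enumerate}
\item $\cU_n=0$ for $n\le0$, and $\omega(\cU_n)$ is a summand of $H_n(\cH)$ for $n>0$.
\item For every $j$, there is an exact sequence
$$0\to H_j\beta\Psi(E)\to H_j(b\kappa)\to H_j(\beta E)\to0 .$$
\item Ayoub's conjecture holds over $k$ if and only if all the $\cU_n$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
By theorem~\ref{thm:cg}, the map $FF_*\cO\to\cO$ is surjective on cohomology, and
$\omega H^{-n}\Psi(\cO)$ is $H_n(\cH)$ for $n>0$ and zero otherwise. Passing to the
summand $E$ and using \eqref{eq:beta} gives (1), (2) and one direction of (3).

Conversely, suppose that $\omega\Psi(E)=0$. The object $\cO$ is a direct sum of
injective hulls of simple motives $V$. The hull of $V$ is a summand of the injective
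object $V\otimes E$, and a shift of $V$ is a summand of some $FP$. Since
$\omega\Psi(FP\otimes E)=B(P)\otimes\omega\Psi(E)=0$, we obtain $\omega\Psi(\cO)=0$.
\end{proof}

\section{Chow groups}

\begin{thm}\label{thm:chow}
The map $r_0$ is surjective if and only if the standard conjectures hold over $k$.
\end{thm}

\begin{proof}
By duality, $r_0$ is surjective if and only if $F:\cC\to\cP$ is full. This implies the
standard conjectures by lemma~\ref{lemma:pure}(3).

Now assume the standard conjectures. Let
$$Z=\fib(\one\to\kappa)\in\DM,\qquad Z'=\fib(\one\to E)\in\cD .$$
By lemmas \ref{lemma:inj} and \ref{lemma:pure}(3), these objects are connective, with
$\pi_0Z=I(-,\one)$ and $\pi_0Z'=I'(-,\one)$. The counit $F\kappa\to E$ induces a map
$FZ\to Z'$. The complex $b\one=\beta\one$ is $\Q$ in degree zero, and it injects into
$H_0(\beta E)$, hence also into $H_0(b\kappa)$. So the long exact sequences and
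lemma~\ref{lemma:conn} give
$$H_1(b\kappa)\cong I(-,\one)\otimes_\cC b,\qquad
H_1(\beta E)\cong I'(-,\one)\otimes_\cP\beta .$$
The map between these is $z\otimes t\mapsto F(z)\otimes t$, and it is surjective by
lemma~\ref{lemma:U}(2).

Let $L\subset I'(-,\one)$ be the $\cP$-submodule generated by the morphisms $F(z)$ with
$z\in I(-,\one)$. We have just shown that $(I'(-,\one)/L)\otimes_\cP\beta=0$. By
lemma~\ref{lemma:nak},
$$I'(-,\one)=L+(I')^2(-,\one).$$
An element of $L(FP)$ is a sum of composites $F(z)\circ u$ with $u:FP\to FP_1$, and $u$
is congruent modulo $I'$ to a morphism coming from $\cC$. Therefore
\begin{equation}\label{eq:gen}
I'(FP,FP')=F\bigl(I(P,P')\bigr)+(I')^2(FP,FP')
\end{equation}
when $P'=\one$. The general case follows on replacing $P$ by $P\otimes P'^\vee$, since
$I$ and $I'$ are tensor ideals.

In a composite of elements of $I'$, the intermediate objects can be taken in $F(\cC)$,
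by lemma~\ref{lemma:pure}(2). So \eqref{eq:gen} gives
$(I')^r\subset F(I)+(I')^{r+1}$ on $F(\cC)$ for every $r\ge1$, and hence
$I'\subset F(I)+(I')^r$. For fixed $P$ and $P'$, the group $(I')^r(FP,FP')$ vanishes for
large $r$ by lemma~\ref{lemma:pure}(4). Thus $I'(FP,FP')$ is in the image of $F$. As $F$
is full modulo $I'$, it is full.
\end{proof}

\section{Higher Chow groups}

\begin{thm}\label{thm:higher}
Let $m\ge0$. Suppose that the standard conjectures hold over $k$, and that $r_j$ is
bijective for $j<m$. Then:
\begin{enumerate}
\item $r_m$ is surjective.
\item $\Gr^W_w\cU_n=0$ whenever $n+w\le m$, and
$$K_m\otimes_\cC b\cong\bigoplus_{n\ge1}\omega\bigl(\Gr^W_{m+1-n}\,\cU_n\bigr).$$
In particular, $K_m=IK_m$ if and only if the right side vanishes.
\end{enumerate}
\end{thm}

For $m>0$, the first hypothesis follows from the second by theorem~\ref{thm:chow}. The
proof rests on the following analogue of the Hurewicz theorem.

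\begin{prop}\label{prop:hur}
Suppose that $J$ is $m$-connective, where $m\ge0$. Then $H_j\beta\Psi(E)=0$ for
$j\le m$, and
$$K_m\otimes_\cC b\cong\pi_mJ\otimes_\cC b\cong H_{m+1}\beta\Psi(E).$$
\end{prop}

\begin{proof}
Put $\Theta=\beta\Psi[-m-1]:\cD\to D(\Q)$. For $P\in\cC$, we have
$\Theta(FP)=b(P\otimes J)[-m]$ by \eqref{eq:Psi}. The object $P\otimes J$ is
$m$-connective, because
$$\pi_j(P\otimes J)(P')=\pi_jJ(P'\otimes P^\vee).$$
So $\Theta(FP)$ has no homology in negative degrees, by lemma~\ref{lemma:conn} applied
to $b$. Passing to summands, the same holds for all objects of $\cP$. We can therefore
apply lemma~\ref{lemma:conn} to $\Theta$ and the connective object $E$. This gives the
stated vanishing. In view of lemma~\ref{lemma:inj}, it also shows that $H_0\Theta(E)$ is
the quotient of $H_0\Theta(\one)$ by the images of the maps $H_0\Theta(u)$, where $u$
runs over the groups $I'(FP,\one)$.

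We claim that these maps are zero. Since $J$ is connective, $r_0$ is surjective, so
$u=F(z)$ with $z\in I(P,\one)$. By \eqref{eq:Psi}, $\Theta(u)$ is a shift of
$b(z\otimes1_J)$. Now $B(z\otimes1_J)=B(z)\otimes1=0$. As $\omega$ is faithful on
$\Ind\cM$, the map $F(z\otimes1_J)$ vanishes on cohomology, and the claim follows from
\eqref{eq:beta}. Thus
\begin{equation}\label{eq:hur}
H_{m+1}\beta\Psi(\one)\cong H_{m+1}\beta\Psi(E).
\end{equation}
Since $FN=\one\oplus\Psi(\one)$ and $m+1>0$, the left side is $H_{m+1}(bN)$. The
connecting map identifies this with
$$H_m(bJ)=\pi_mJ\otimes_\cC b .$$
This proves the second isomorphism.

For the first, by \eqref{eq:J} it is enough to show that the map
$$\pi_{m+1}N\otimes_\cC b\to\pi_mJ\otimes_\cC b\cong H_{m+1}(bN)$$
is zero. It sends $v\otimes t$ to $b(v)t$, where $v:P[m+1]\to N$. The composite of $v$
with $N\to\kappa$ vanishes because $\pi_{m+1}\kappa=0$. On the other hand,
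$H_{m+1}(bN)\to H_{m+1}(b\kappa)$ is injective, since it is \eqref{eq:hur} followed by
the injection of lemma~\ref{lemma:U}(2). Therefore $b(v)t=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:higher}]
For $m=0$, part (1) is theorem~\ref{thm:chow}. Let $m>0$ and $Q=\coker r_m$. By
\eqref{eq:J}, the object $J$ is $(m-1)$-connective and $\pi_{m-1}J=Q$. The proposition
gives
$$Q\otimes_\cC b\cong K_{m-1}\otimes_\cC b=0 .$$
By lemma~\ref{lemma:nak}, $Q=IQ$, and so $Q=I^rQ$ for all $r$.

Fix $P\in\cC$, and choose $d$ so that $FP$ has no cohomology in degrees $>d$. An element
of $(I^r\pi_mN)(P)$ is a sum of composites
$$FP\stackrel{u}{\longrightarrow}FP'\longrightarrow\one[-m]$$
with $u\in(I')^r$. By lemma~\ref{lemma:pure}(4), $u$ factors through
$\tau^{\le d-r}FP'$. This has no nonzero map to $\one[-m]$ once $d-r<m$. Hence
$Q(P)=(I^rQ)(P)=0$, which proves (1).

It follows that $J$ is $m$-connective. Part (2) is now the proposition, rewritten by
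means of \eqref{eq:beta} and lemmas \ref{lemma:U}(1) and \ref{lemma:nak}.
\end{proof}

\begin{cor}\label{cor:field}
Suppose that the standard conjectures and Ayoub's conjecture hold over $k$. Then
$K_0=\bigcap_rI^r(-,\one)$. If in addition the ideal $I$ is nilpotent, then $J=0$.
\end{cor}

\begin{proof}
By the theorem, $K_0=IK_0\subset\bigcap_r I^r(-,\one)$. The opposite inclusion comes from
lemma~\ref{lemma:pure}(4). Now let $I$ be nilpotent, and assume inductively that $r_j$ is
bijective for $j<m$. Then $r_m$ is surjective, and $K_m=IK_m=I^2K_m=\dots=0$. So all the
$r_m$ are bijective, and all the modules $\pi_jJ$ vanish.
\end{proof}

\section{Motivic sheaves}

We now apply these results with $k=\Qb$. The \emph{Bloch--Beilinson conjecture} will mean
the following statement: for every smooth projective variety $X$ over $\Qb$, the
Abel--Jacobi map
$$\CH^p(X)_{\mathrm{hom}}\to\Ext^1_{\mathrm{MHS}}\bigl(\Q,H^{2p-1}(X)(p)\bigr)$$
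is injective.

\begin{thm}\label{thm:main}
Assume the standard conjectures over $\Qb$, and let $K$ be any subfield of $\C$.
\begin{enumerate}
\item Over $K$, the map $r_0$ is surjective. One has
$\Ext^{2n}_{\cM(K)}(\one,\Q(n))=0$ for $n>0$, and
$$\Ext^1_{\cM(K)}(\one,H_1(A))\cong A(K)\otimes\Q$$
for every abelian variety $A$ over $K$.

\item Assume also the Bloch--Beilinson conjecture. Then over $K$, the map $r_0$ is
bijective and $r_1$ is surjective. The Chow groups of smooth projective $K$-varieties
have finite filtrations, respected by correspondences, such that
$$\Gr^\nu\CH^p(X)\cong\Ext^\nu_{\cM(K)}\bigl(\one,H^{2p-\nu}(X)(p)\bigr).$$
Furthermore, $\Ext^1_{\cM(K)}(\one,\Q(1))\cong K^\times\otimes\Q$.

\item Assume the Bloch--Beilinson conjecture, or merely that $I$ is nilpotent over $\Qb$.
Then Ayoub's conjecture holds over $\Qb$ if and only if
$$F:\DM_c(S)\to D^b\cM(S)$$
is an equivalence for every quasiprojective variety $S$ over every field of
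characteristic zero.
\end{enumerate}
\end{thm}

Two lemmas are needed first.

\begin{lemma}\label{lemma:base}
If $J_{\Qb}$ is $m$-connective, then so is $J_K$ for every $K\subset\C$. If $J_{\Qb}=0$,
then $J_S=0$ for every $S$.
\end{lemma}

\begin{proof}
By theorem~\ref{thm:tubach}, all of these objects are pullbacks of $J_\Q$. For a Chow
motive $P$ over $\Q$, continuity of $\DM$ gives
$$\pi_jJ_{\Qb}(P_{\Qb})=\varinjlim_L\pi_jJ_L(P_L),$$
where $L$ runs over number fields. The transition maps are injective, because there are
transfers and the coefficients are rational. So $J_\Q$ is $m$-connective, or zero, if
$J_{\Qb}$ is. Pullback to $K$ preserves colimits and Chow motives, and so it preserves
$m$-connective objects by lemma~\ref{lemma:conn}(1).
\end{proof}

\begin{lemma}\label{lemma:bb}
The Bloch--Beilinson conjecture implies that $K_0=0$ and $I^2=0$ over $\Qb$.
\end{lemma}

\begin{proof}
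If $z\in\CH^p(X)$ is homologically trivial, then $r_0(z)$ has a leading component in
$\Ext^1_\cM(\one,H^{2p-1}(X)(p))$. This is the extension obtained from the cohomology of
the complement of the support of $z$, and its Hodge realization is the Abel--Jacobi class
\cite[\S 9]{jannsen}. The component vanishes if $r_0(z)=0$. It also vanishes if $z\in I^2$,
by lemma~\ref{lemma:pure}(4). In either case $z=0$. By duality, this covers all morphisms
of Chow motives.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
By theorem~\ref{thm:chow} and lemma~\ref{lemma:base}, $J_K$ is connective. So $r_0$ is
surjective over $K$. The case $X=\Spec K$, $p=n$ gives the vanishing in (1). Next let $X$
be the dual of $A$ and $p=1$, so that $H^1(X)(1)=H_1(A)$. By lemma~\ref{lemma:pure}(1),
each class in $\Ext^1(\one,H_1(A))$ is the leading component of a morphism
$\one\to R\Gamma(X)(1)[2]$ which vanishes on cohomology. It therefore comes from a
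homologically trivial divisor, that is, from $A(K)\otimes\Q$. This element is unique,
since the Hodge realization recovers its image in $A(\C)\otimes\Q$.

Under the assumptions of (2), $r_0$ is bijective over $\Qb$ by lemma~\ref{lemma:bb}. Then
$r_1$ is surjective over $\Qb$ by theorem~\ref{thm:higher}. Thus $J_{\Qb}$ is
$1$-connective, and so is $J_K$. This is the first assertion of (2). Filter
$$\CH^p(X)\cong\Hom(\one,R\Gamma(X)(p)[2p])$$
by the canonical truncations of $R\Gamma(X)(p)[2p]$. The filtration is functorial, and it
has the stated quotients by lemma~\ref{lemma:pure}(1). For $X=\Spec K$ and $p=1$, the map
$r_1$ is a surjection
$$K^\times\otimes\Q=\CH^1(K,1)\to\Ext^1(\one,\Q(1)).$$
It is injective because the Hodge realization of the image of $a$ is
$\log a\in\C/2\pi i\Q$.

In (3), the ideal $I$ is nilpotent under either assumption. If Ayoub's conjecture holds
over $\Qb$, then $J_{\Qb}=0$ by corollary~\ref{cor:field}. Hence $N_S=\one$ for all $S$ by
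lemma~\ref{lemma:base}, and theorem~\ref{thm:tubach} gives the equivalence on passing to
compact objects. Conversely, if $F$ is an equivalence for $S=\Spec\Qb$, then $\Psi=0$, and
Ayoub's conjecture follows from lemma~\ref{lemma:U}(3).
\end{proof}

\begin{cor}
Assume the standard conjectures, the Bloch--Beilinson conjecture and Ayoub's conjecture,
all over $\Qb$. Then $\DM_c(S)$ has a motivic $t$-structure for every $S$ as above, and it
is the derived category of the heart. For every field $K$ of characteristic zero, the
motivic cohomology $H^i(K,\Q(n))$ vanishes when $i\le0<n$.
\end{cor}

\begin{proof}
Transport the standard $t$-structure of $D^b\cM(S)$. For the last statement, we can
suppose that $K$ is finitely generated, and embed it in $\C$. Then
$H^i(K,\Q(n))=\Hom_{D^b\cM(K)}(\one,\Q(n)[i])$. This is zero for $i<0$, and for $i=0$ by
weights.
\end{proof}

\begin{rmk}
The passage through $\Qb$ is needed for this proof. Ayoub's conjecture gives only
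$K_m=IK_m$, and the ideal $I$ is not nilpotent over $\C$.
\end{rmk}

\end{document}
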